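\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gb}{\bar g}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Every hyperk\"ahler ALE space is a singularity model of Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that each of Kronheimer's hyperk\"ahler ALE four-manifolds, of type $A$, $D$ or $E$ and with arbitrary periods, is the blow-up limit of a finite time singularity of Ricci flow on a closed four-manifold. The flows live on connected sums of copies of $S^2\times S^2$, and no continuous symmetry is imposed. As $t\to T$ the logarithm of their maximal curvature is comparable to $(T-t)^{-1/2}$. At larger scales one sees the flat orbifold $\R^4/\Gamma$, the Bryant soliton divided by $\Gamma$, and the cylinder $\R\times S^3/\Gamma$.
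\end{abstract}

\tableofcontents

\section{Introduction}
We establish the following fact about Ricci flow in dimension four.
\begin{center}
\parbox{0.8\linewidth}{\textit{Every non-flat hyperk\"ahler ALE space is the blow-up limit of a finite time singularity of Ricci flow on a closed four-manifold.}}
\end{center}
These spaces were constructed and classified by Kronheimer \cite{KrI,KrII}. They account for all known simply connected, non-flat, Ricci flat asymptotically locally Euclidean (ALE) four-manifolds. There is one family for each Dynkin diagram of type $A$, $D$ or $E$, and a family of rank $k$ depends on $3k$ periods. We realize every member of every family.

\subsection{Background}
By Bamler's structure theory \cite{Bam}, tangent flows of four-dimensional Ricci flow are shrinking solitons that may have orbifold points. Ricci flat ALE spaces are the natural candidates for what bubbles off at such points. Which of them actually form in finite time is therefore a basic question about the list of singularity models.

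Appleton \cite{App} showed that the Eguchi-Hanson space, which is the case $A_1$, forms on the non-compact manifold $TS^2$. His proof reduces the flow to one space variable by means of a $U(2)$ symmetry. He asked whether other ALE spaces can occur \cite[Question 3]{App}, and whether such a singularity can occur on a closed manifold \cite[Question 1]{App}. No other Kronheimer space has cohomogeneity one, so his method does not apply to them.

ALE bubbles have also been produced in infinite time. Brendle and Kapouleas \cite{BrK} built an ancient flow with Eguchi-Hanson bubbles. Deruelle and Ozuch \cite{DO} built ancient and immortal flows in which arbitrary Kronheimer spaces bubble off Einstein orbifolds. Extending Biquard's obstruction \cite{Biq}, they found the differential equation that drives the periods of a bubble, and they conjectured that immortal flows of this kind exist over quotients of the Bryant soliton. Our theorem is a finite time counterpart of that conjecture. For the stability of a fixed ALE space see \cite{DK,KP}. The phenomenon studied here does not occur for compact K\"ahler surfaces, whose finite time singularities are of Type I \cite{CCHZ}.

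\subsection{Overview of setup}
Angenent, Isenberg and Knopf \cite{AIK} constructed a rotationally symmetric flow on $S^4$ that shrinks to a point at time $T$ and forms a Bryant soliton at each pole. The scalar curvature $s(t)$ at the poles is of order $(T-t)^{-3/2}$. We divide this flow by $\Gamma\subset SU(2)$ and replace the two orbifold points by small copies of an ALE space.

In our normalization the equation of Deruelle and Ozuch says that the periods $\zeta$ of the bubble should satisfy
\begin{equation}\label{eq:ode}
\dot\zeta=\big(2W^+-\tfrac13R\big)\zeta ,
\end{equation}
where the curvature is that of the orbifold at its singular point. On the symmetric background $W^+=0$ and $\int^T s\,dt=\infty$. So the bubble should shrink to a point by time $T$ without changing shape.

Two things have to be overcome. The background is unstable, and the bubbles perturb it. Moreover, since $\int^Ts\,dt$ diverges, an error in \eqref{eq:ode} that is merely $o(s)$ could distort the bubble without bound.

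\subsection{Precise statement of results}
We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

\begin{thm}\label{thm:main}
Let $(X,g_*)$ be a non-flat hyperk\"ahler ALE four-manifold asymptotic to $\R^4/\Gamma$, and let $k=b_2(X)$. Then there are a smooth Ricci flow $g(t)$, $t\in[t_0,T)$, $T<\infty$, on $M=\#_k(S^2\times S^2)$ and a function $\eps(t)$ with
$$\log\big(1/\eps(t)\big)\asymp (T-t)^{-1/2}$$
such that the following holds. Let $t_i\to T$ be any sequence, and let $x_i$ be a maximum point of $|Rm|(\cdot,t_i)$.
\begin{enumerate}[label=(\roman*)]
\item The pointed flows $\big(M,\eps(t_i)^{-2}g(t_i+\eps(t_i)^2t),x_i\big)$, $t\le0$, subsequentially converge, in the smooth Cheeger-Gromov sense, to the stationary flow $(X,g_*)$.
\item As $t\to T$ we have $\max|Rm|\asymp\eps(t)^{-2}$ and $\max R\asymp(T-t)^{-3/2}$.
\item If $\eps(t_i)\ll\ell_i\ll(T-t_i)^{3/4}$, then $(M,\ell_i^{-2}g(t_i),x_i)$ converges to $\R^4/\Gamma$. If $\ell_i=(T-t_i)^{3/4}$, it converges to the Bryant soliton divided by $\Gamma$. In both cases the convergence is smooth away from the orbifold point. For suitable other base points, $(T-t_i)^{-1}g(t_i)$ converges to the round cylinder $\R\times S^3/\Gamma$.
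\end{enumerate}
\end{thm}

\begin{remark}
The limit in (i) is the prescribed metric itself, along every sequence of times. Thus Appleton's Question 3 has a positive answer for all of Kronheimer's spaces, and on closed manifolds. Part (iii) exhibits in our examples the four kinds of blow-up limits that \cite[Conjecture 1]{App} predicts for his.
\end{remark}

\subsection{Outline of paper and proofs}
Section 2 collects what we use about Kronheimer's spaces, the curvature of $\Lambda^+$, and the background flow.

\smallskip\noindent\textbf{Outline of section 3.} We prove three Liouville theorems. The one on $\kappa$-solutions adapts the vanishing theorem of Bamler and Kleiner \cite{BK}, which rests on an inequality of Anderson and Chow \cite{AC}.

\smallskip\noindent\textbf{Outline of section 4.} We define a finite dimensional family of initial metrics, and three open conditions that keep their flows near the expected picture.

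\smallskip\noindent\textbf{Outline of section 5.} We analyze the bubble without fixing a gauge or constructing an approximate solution. The tool is the curvature of $\Lambda^+$. Its self-dual part solves a heat equation in which the large curvature $W^-$ does not appear. Its anti-self-dual part is controlled by the Bianchi identity, together with the fact that the curvature of a nearly trivial connection is nearly exact. This yields \eqref{eq:ode} with an integrable error.

\smallskip\noindent\textbf{Outline of section 6.} Away from the bubble we compare with the background by harmonic map heat flow. If finitely many modes vanish at a final time, the difference is bounded by a high power of $T-t$. The use of blow-ups to prove a weighted estimate follows \cite{BK}.

\smallskip\noindent\textbf{Outline of section 7.} A degree argument chooses the unstable modes and the periods simultaneously. It plays the role of the Wa\.zewski arguments in \cite{AIK,Sto,KO}.

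\subsection{Further questions}
Our flows are obtained by tuning finitely many parameters, and we make no claim about their stability. We also do not treat free quotients of Kronheimer's spaces.
\begin{question}
Can a prescribed Kronheimer space form on every closed four-manifold that contains its configuration of $(-2)$-spheres, for instance on $K3$?
\end{question}

\section{Preliminaries}
\subsection{Notation}
We put $\tau=T-t$ and $\tau_i=T-t_i$. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $(X,g_*)$, on the background flow, and on any number of derivatives or size $L$ of a region that has been fixed. The small constant $\delta>0$ depends only on $(X,g_*)$ and the background flow. The time derivative in Uhlenbeck's moving frame is $D_t$. The curvature operator $Rm$ of the unit sphere is the identity of $\Lambda^2$.

\subsection{Kronheimer's spaces}
Orient $X$ so that its K\"ahler forms are self-dual. A \emph{frame} of $\Lambda^+$ is an oriented orthogonal triple $\omega=(\omega_1,\omega_2,\omega_3)$ of self-dual forms of length $\sqrt2$. The class in
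$$V=H^2(X;\R)\otimes\R^3$$
of a parallel frame of a hyperk\"ahler metric is called a \emph{period} of the metric. Let $\zeta_*$ be a period of $g_*$, and let $\cO=SO(3)\zeta_*$. We use the following results of \cite{KrI,KrII}.
\begin{itemize}
\item $X$ is diffeomorphic to the minimal resolution of $\C^2/\Gamma$. It is a plumbing of $k$ spheres $S_1,\dots,S_k$ along a tree, with even, negative definite intersection form.
\item For $\zeta$ near $\zeta_*$ there are hyperk\"ahler structures $(g_\zeta,\omega_\zeta)$ on $X$ with period $\zeta$, depending smoothly on $\zeta$, with $g_{\zeta_*}=g_*$. In one coordinate system at infinity, $|\partial^j(g_\zeta-g_{eucl})|\lesssim|x|^{-4-j}$ for all $j$.
\item Two hyperk\"ahler ALE metrics on $X$ with the same period are isometric.
\end{itemize}
Extend $|x|$ to a smooth function $X\to[1,\infty)$ and put $X_L=\{|x|\le L\}$. Fix $L_0$ so large that the coordinates are defined for $|x|\ge L_0/2$ and that $X_{L_0}$ contains the spheres $S_a$. We call $X_{L_0}$ the \emph{core}.

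\begin{lem}\label{lem:recog}
For $\delta$ small the following holds.
\begin{enumerate}[label=(\alph*)]
\item Let $g$ be a hyperk\"ahler metric on $X$ with $|g-g_*|\le\delta$ and with a period in $\cO$. Then there is an isometry $(X,g_*)\to(X,g)$ that acts trivially on $H_2(X)$.
\item Let $g$ be a metric on $(\R^4\setminus\{0\})/\Gamma$ with $Ric=0$, $W^+=0$ and $\sum_{j\le2}|x|^j|\partial^j(g-g_{eucl})|\lesssim\delta$. Then $g$ is isometric to $g_{eucl}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The metric $g$ is Ricci flat with Euclidean volume growth, so it is ALE \cite{CN,BKN}. Hence there is an isometry $\iota:(X,g_*)\to(X,g)$. As a self-map of $(X,g_*)$ it is $(1+\delta)$-bi-Lipschitz. Such maps cannot move the core far out, where balls of bounded radius are contractible. As $\delta\to0$ they therefore subconverge to isometries of $g_*$. So for small $\delta$ the map $\iota$ is homotopic on the core to an isometry of $g_*$, and we compose $\iota$ with the inverse of that isometry.

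(b) The refined Kato inequality $|\nabla W^-|^2\ge\frac53|\nabla|W^-||^2$ of \cite{CGH} shows that $u=|W^-|^{1/3}$ satisfies $\Delta u\ge-C\delta|x|^{-2}u$. The function $v=|x|^{-1/3}+|x|^{-1}$ satisfies $\Delta v\le-c|x|^{-2}v$. Since $u\lesssim|x|^{-2/3}$, the quotient $u/v$ tends to zero at both ends, and the maximum principle gives $u=0$.

Thus $g$ is flat. Its universal cover becomes complete after adding one point, so the developing map identifies this cover with $\R^4$ minus a point. Hence $g$ is a flat cone whose group has order $|\Gamma|$. There are finitely many such cones, and for small $\delta$ no two of them are $(1+C\delta)$-bi-Lipschitz equivalent.
\end{proof}

\subsection{The curvature of $\Lambda^+$}
On an oriented four-manifold let $F$ be the restriction of $Rm$ to $\Lambda^+$. Up to a constant it is the curvature of the bundle $\Lambda^+$. Write $F=A+B$, where
$$A=W^++\tfrac{R}{12}:\Lambda^+\to\Lambda^+,\qquad B:\Lambda^+\to\Lambda^-,$$
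so that $B$ is the traceless Ricci tensor. A simply connected manifold is hyperk\"ahler exactly when $F=0$. The second Bianchi identity reads
\begin{equation}\label{eq:bianchi}
d_\nabla F=0 .
\end{equation}
Under Ricci flow, Hamilton's equations for the blocks of $Rm$ \cite{Ham86} give
\begin{equation}\label{eq:blocks}
|(D_t-\Delta)A|\lesssim|F|^2,\qquad |(D_t-\Delta)B|\lesssim|Rm|\,|B| .
\end{equation}
If a frame evolves by $D_t\omega=0$, then by Appendix A
\begin{equation}\label{eq:frame}
\partial_t\omega_j=-\tfrac R2\omega_j+2A\omega_j-2F\omega_j,\qquad |D_t\nabla\omega|\lesssim|\nabla A| .
\end{equation}
In any frame, $F\omega_j$ is an exact form plus a quadratic expression in the connection forms. So for a closed surface $S$
\begin{equation}\label{eq:exact}
\Big|\int_SF\omega_j\Big|\lesssim\operatorname{area}(S)\,\sup_S|\nabla\omega|^2 .
\end{equation}

\begin{lem}\label{lem:frames}
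Let $L\ge L_0$, and let $g$ be a metric on $X_{2L}$ that is $\delta$-close to $g_*$ in $C^3$. If $|F|\le\vartheta$ with $\vartheta$ small, then there is a frame on $X_L$ with $|\nabla\omega|\lesssim\vartheta$.
\end{lem}
\begin{proof}
Take a fixed good cover by small balls, with a radially parallel frame on each. These frames satisfy the estimate, so the transition functions are within $C\vartheta$ of constants in $C^1$. After constant rotations, the transition functions along a maximal tree of the nerve are within $C\vartheta$ of the identity. The nerve is simply connected, so the cocycle condition shows the same for all of them. Now patch with a partition of unity and orthonormalize.
\end{proof}

\subsection{The background flow}
We use the four-dimensional solution of order $4$ from \cite{AIK}.

\begin{thm}[{\cite[Main Theorem and Section 1]{AIK}}]\label{thm:AIK}
There is a rotationally symmetric Ricci flow $\gb(t)$, $t\in[0,T)$, on $S^4$, invariant under reflection in the equator $\Sigma$, with the following behavior as $t\to T$. The volume and the distance from $\Sigma$ to the poles $o_\pm$ tend to zero. The maximum of $|Rm|$ is attained at the poles and is asymptotic to a multiple of $\tau^{-3/2}$. At the poles $\tau^{-3/2}\gb(t)$ converges to a Bryant soliton. At $\Sigma$ the metric $\tau^{-1}\gb(t)$ converges to the cylinder $dy^2+4g_{S^3}$.
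\end{thm}

Perelman's canonical neighborhood theorem holds for closed rotationally symmetric flows; see \cite[Proposition 4.3]{GZ}, and \cite{BHZ} for arbitrary initial data. It says that at points of large curvature the scalar curvature controls $Rm$, and that after rescaling by it the flow is smoothly close to a rotationally symmetric $\kappa$-solution. By a $\kappa$-solution we mean a complete, non-flat, $\kappa$-non-collapsed ancient flow with bounded non-negative curvature operator.

Since the volume of $\gb$ tends to zero, non-collapsing implies that $R_{\gb}\to\infty$ uniformly. For $t$ near $T$ define
$$\lambda=\tau^{3/4},\quad r=R_{\gb}^{-1/2},\quad \sigma=\dist(\cdot,\{o_\pm\}),\quad d=\big(\tau+\dist(\cdot,\Sigma)^2\big)^{1/2},\quad s(t)=R_{\gb}(o_+,t).$$
The canonical neighborhood theorem gives $|\nabla^jRm|\lesssim r^{-2-j}$ and $|\partial_tr^2|\lesssim1$. Therefore
\begin{equation}\label{eq:bg}
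\lambda\lesssim r\lesssim\sqrt\tau,\qquad s\asymp\tau^{-3/2},\qquad|s'|\lesssim\tau^{-3},\qquad|Rm_{\gb}-\tfrac s{12}|\lesssim\sigma\lambda^{-3}.
\end{equation}
Perelman's distortion estimate \cite[Lemma 8.3(b)]{Per} gives
\begin{equation}\label{eq:distort}
\partial_t\dist(y,\Sigma)\ge-C/r(y,t).
\end{equation}
Integrating up to time $T$ shows that $\sqrt\tau\le d\lesssim\tau^{1/4}$. The size of the bubble will be
\begin{equation}\label{eq:eps}
\eps(t)=\exp\Big(-\frac16\int_0^ts\Big).
\end{equation}
Then $\log(1/\eps)\asymp\tau^{-1/2}$ for $t$ near $T$. In particular $\eps$ is smaller than every power of $\tau$.

\section{Liouville theorems}
Each estimate in sections 5 and 6 is proved by a blow-up argument that ends in one of the lemmas below. Let $I$ be $(-\infty,0]$ or a compact interval $[a,0]$. From now on
$$\gamma=1/100 .$$

\begin{lem}\label{lem:heat}
Let $N$ be $\R^4\setminus\{0\}$, or $X$ with a Ricci flat metric uniformly equivalent to $g_*$. Let $u\ge0$ be a subsolution of the heat equation on $N\times I$ with $u\le C(|x|^{-\gamma}+|x|^{-1})$. If $I=[a,0]$ assume $u(\cdot,a)=0$. Then $u=0$.
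\end{lem}
\begin{proof}
For $t'<t$ the function $u(\cdot,t)$ is bounded by the solution of the heat equation that starts from $u(\cdot,t')$. On $\R^4\setminus\{0\}$ this follows by subtracting small multiples of the superharmonic function $|x|^{-3/2}$. Take $t'=a$, or let $t'\to-\infty$ and use the Gaussian upper bound for the heat kernel.
\end{proof}

The Lichnerowicz heat equation on a Ricci flow is
\begin{equation}\label{eq:lich}
D_th_{ij}=\Delta h_{ij}+2R_{ikjl}h_{kl}.
\end{equation}

\begin{lem}\label{lem:kappa}
Let $h$ solve \eqref{eq:lich} for $t\in I$ on a rotationally symmetric four-dimensional $\kappa$-solution, with $|h|\le CR^{3/2}$. If $I=[a,0]$ assume $h(\cdot,a)=0$. Then $h=0$.
\end{lem}
\begin{proof}
For $I=[a,0]$ this is uniqueness of bounded solutions. Let $I=(-\infty,0]$. By Appendix A we have $R_{ikjl}h_{ij}h_{kl}\le|Ric|^2|h|^2/R$. So the bounded function $u=|h|/R$ satisfies
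$$\partial_tu\le\Delta u+2\langle\nabla\log R,\nabla u\rangle .$$
Suppose $\sup u>0$. Since $u\le CR^{1/2}$, the scalar curvature is bounded below along a sequence of points at which $u$ approaches its supremum. Take a pointed limit along this sequence. On the limit $u$ attains its supremum, so it is constant at all earlier times by the strong maximum principle. Then $R\ge c>0$ on a complete ancient flow of bounded curvature. This contradicts $\partial_tR\ge\Delta R+\frac12R^2$.
\end{proof}

Now consider the shrinking cylinder $dz^2+4\tau g_{S^3}$. Put $y=z/\sqrt\tau$, and identify a tensor $h$ at time $t$ with the tensor $\tau^{-1}h$ on $(\R\times S^3,dy^2+4g_{S^3})$. This identification preserves norms, and \eqref{eq:lich} becomes
$$\tau\partial_\tau h=\mathcal Lh,\qquad\mathcal L=-\partial_y^2+\tfrac y2\partial_y+\mathcal A .$$
Here $\mathcal A$ is a self-adjoint elliptic operator on $S^3$. We have $\mathcal A\ge-1$, because $2R_{ikjl}h_{ij}h_{kl}\le|h|^2/\tau$. In $L^2(e^{-y^2/4})$ the operator $\mathcal L$ has discrete spectrum. Its eigentensors are Hermite polynomials of degree $j$ times eigentensors of $\mathcal A$, with eigenvalue at least $\frac j2-1$.

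Fix $\mu\in(98.5,99)$ that is not an eigenvalue, and put
$$m=2\mu+3\in(200,201).$$
Let $\cU$ be the span of the eigentensors with eigenvalue less than $\mu$ that are invariant under $\Gamma$ and under $y\mapsto-y$. Let $\Pi$ be the orthogonal projection onto $\cU$. Elements of $\cU$ are polynomials in $y$ of degree less than $m-1$.

\begin{lem}\label{lem:cyl}
Let $0\le\tau_1\le\tau_0\le\infty$. Let $h$ be an invariant solution of \eqref{eq:lich} on the cylinder for $\tau\in[\tau_1,\tau_0]\cap(0,\infty)$, with $|h|\le C\tau^\mu(1+|y|)^m$. If $\tau_0<\infty$ assume $h(\tau_0)\in\cU$. If $\tau_1>0$ assume $\Pi h(\tau_1)=0$. Then $h=0$.
\end{lem}
\begin{proof}
The coefficient of an eigentensor with eigenvalue $\nu$ equals $c\tau^\nu$ and is $O(\tau^\mu)$. If $\nu>\mu$, then $c=0$ by the condition at $\tau_0$ or by letting $\tau\to\infty$. If $\nu<\mu$, then $c=0$ by the condition at $\tau_1$ or by letting $\tau\to0$.
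\end{proof}

\section{A family of Ricci flows}
In this section we define the flows among which we will find the one in Theorem \ref{thm:main}. The initial time $t_0$ is close to $T$, and $\eps_0=\eps(t_0)$.

\subsection{The initial metrics}
On $S^4$ let $y$ be the signed distance to $\Sigma$ divided by $\sqrt\tau$. Choose a continuous function $Y(t)\to\infty$ that grows so slowly that, on $\{|y|\le4Y\}$, the difference between $\tau^{-1}\gb(t)$ and $dy^2+4g_{S^3}$ tends to zero with all derivatives. On this set we identify tensors on $S^4$ with tensors on the cylinder, as in section 3. Let $\chi_t=\chi(y/Y(t))$, where $\chi$ is an even cutoff that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

Give $V$ an $SO(3)$-invariant inner product, and let $\mathcal N$ be the normal space of $\cO$ at $\zeta_*$. For a small $\beta>0$, independent of $t_0$, our parameters are
$$q=(p,\zeta)\in\cB=\{p\in\cU:|p|<\beta\}\times\{\zeta\in\zeta_*+\mathcal N:|\zeta-\zeta_*|<\beta\}.$$
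Start with the metric $\gb(t_0)+\tau_0^\mu\chi_{t_0}p$ on $S^4/\Gamma$. In normal coordinates at $o_+$, replace the ball of radius $2\sqrt{\eps_0}$ by the corresponding part of $X$, using $x\mapsto\eps_0x$. Use the metric $\eps_0^2g_\zeta$ for $\eps_0|x|\le\sqrt{\eps_0}$, and interpolate with a cutoff for $\sqrt{\eps_0}\le\eps_0|x|\le2\sqrt{\eps_0}$. Do the mirror image of this at $o_-$.

The resulting manifold $M$ is the double of $X_L$. It is diffeomorphic to $\#_k(S^2\times S^2)$ by \cite[Corollary 5.1.6]{GS}. Let $g(t)=g_q(t)$ be the Ricci flow starting from this metric at time $t_0$. It is invariant under the reflection. We therefore state everything on the open half $M^+\cong X$ that contains the first bubble, oriented like $X$.

\subsection{The comparison map}
Let $\cK\subset M^+$ be the core $X_{L_0}$ of the glued-in bubble. This set does not move with time. Remove the interiors of $\cK$ and its mirror image from $M$, and let $\widetilde M\cong S^3\times[-1,1]$ be the universal cover of what remains. Let $\varphi:\widetilde M\to S^4$ solve the harmonic map heat flow
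$$\partial_t\varphi=\Delta_{g(t),\gb(t)}\varphi,\qquad\varphi=o_\pm\ \text{ on the two boundary components}.$$
At time $t_0$ we take the identification given by the construction. Near the poles we multiply it, in normal coordinates, by a cutoff that vanishes near $\cK$ and equals $1$ outside $X_{2L_0}$. By \cite{Ham75} a smooth solution exists for a short time. It is unique, equivariant, and depends continuously on $q$.

\subsection{Controlled flows}
We measure distance from the bubble by an intrinsic quantity:
$$\rho(x,t)=\inf\big\{\ell>0:\ H_2(B_{g(t)}(x,\ell);\R)\to H_2(M;\R)\text{ is non-zero}\big\}.$$
It is $1$-Lipschitz in $x$ and continuous in $(q,t)$. We use three scales,
$$\rho_1=\tau^{201},\qquad\rho_2=\tau^{200},\qquad\rho_3=\tau^{10}.$$
On $S^4$ we use the weight
$$w=w_1+w_2,\qquad w_1=r^{-3}d^m(1+\lambda/\sigma)^\gamma,\qquad w_2=\delta\rho_2/\sigma .$$
By \eqref{eq:bg} and $\sqrt\tau\le d\lesssim\tau^{1/4}$,
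\begin{equation}\label{eq:w}
\tau^\mu(d/\sqrt\tau)^m\lesssim w_1\lesssim\tau^{45}\ \text{ for }\sigma\ge\rho_2/2,\qquad w_2\lesssim\tau^{100}w_1\ \text{ for }\sigma\gtrsim\lambda .
\end{equation}
Finally, put $A'=A-\frac s{12}$ and $F'=A'+B$.

\begin{definition}\label{def:control}
A pair $(q,t_1)\in\cB\times[t_0,T)$ is \emph{controlled} if $g$ and $\varphi$ exist smoothly on $[t_0,t_1]$ and the following holds at each time of this interval.
\begin{enumerate}[label=(C\arabic*)]
\item There is an embedding $\Psi:\{x\in X:\eps|x|\le2\rho_3\}\to M^+$, inducing the identity on $H_2$, with
$$\sum_{j\le3}|x|^j\big|\nabla^j(\eps^{-2}\Psi^*g-g_*)\big|_{g_*}<\delta .$$
We call such a $\Psi$ a \emph{chart}.
\item $|F'|<\tau^5\rho^{-\gamma}$ on $\{\rho\le\rho_3\}$.
\item On $\{\rho\ge\rho_2\}$ we have $\sigma\circ\varphi>\rho_2/2$ and $|\varphi^*\gb-g|_g<w\circ\varphi$. On $\{\rho\le\rho_2\}$ we have $\dist(\varphi,o_+)<2\rho_2$. These conditions are imposed at points of $\widetilde M$.
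\end{enumerate}
\end{definition}

The set $\Omega$ of controlled pairs is open in $\cB\times[t_0,T)$. From now on, $o(1)$ denotes a quantity that tends to zero as $t_0\to T$, uniformly over controlled pairs.

At time $t_0$, the metric in the gluing annulus differs from $g_{eucl}$ by $O(\eps_0^4\rho^{-4}+\rho^2\lambda^{-2})$, with corresponding bounds on derivatives. Together with \eqref{eq:bg} this gives
\begin{equation}\label{eq:init}
|F'|\lesssim\tau^{-3/2}\ \text{ for }\rho\le3\sqrt{\eps_0},\qquad|F'|\lesssim\tau^7\ \text{ for }3\sqrt{\eps_0}\le\rho\le\rho_3 .
\end{equation}
The perturbation near the equator satisfies
\begin{equation}\label{eq:inith}
|\tau_0^\mu\chi_{t_0}p|\lesssim\beta\tau_0^\mu(d/\sqrt{\tau_0})^{m-1}.
\end{equation}
Hence $(q,t_0)$ is controlled for all $q\in\cB$, if $\beta$ is small and $t_0$ is close to $T$. The initial data also satisfy the corresponding scale-invariant bounds on all derivatives. So the local parabolic estimates used below hold up to time $t_0$.

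\subsection{First consequences}
\begin{lem}\label{lem:basic}
For $t_0$ close to $T$, a controlled flow has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\rho\gtrsim\eps$, and $\rho$ differs by $O(\eps)$ from the distance to the union of $\Psi(X_{L_0})$ and its mirror image. On $\{\rho\le\rho_3\}$ we have $|Rm|\lesssim\rho^{-2}$. On $\{\rho\le\rho_3/4\}$ the function $\rho$ is locally Lipschitz in $t$, and
$$|\partial_t\rho+\tfrac s4\rho|\lesssim\tau^5\rho^{1-\gamma}.$$
\item $\cK\subset\{\rho\le\rho_1\}$.
\item $\sigma\circ\varphi\asymp\rho$ on $\{\rho\ge\rho_2\}$, and $\varphi$ is a diffeomorphism over $\{\sigma>2\rho_2\}$. For $\sigma\ge10\rho_2$ the tensor $h=\varphi_*g-\gb$ satisfies $|\nabla^jh|\lesssim w\min(r,\sigma)^{-j}$.
\item $|Rm_g-\frac s{12}|\lesssim\tau^7$ on $\{\tau^{11}\le\rho\le100\rho_3\}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The spheres in the two cores form a basis of $H_2(M;\R)$, and the intersection form is non-degenerate. So a ball that misses both cores carries no homology. By (C1), a core has diameter $O(\eps)$ and balls of radius $c\eps$ near it are contractible. This proves the first two statements, and the curvature bound follows from (C1).

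Next, $\rho(x,t)$ is the infimum of $\max_{x'\in Z}\dist_t(x,x')$ over cycles $Z$ that are non-zero in homology. For nearly optimal $Z$, the minimizing geodesics from $x$ to $Z$ lie in $\{\rho\le3\rho(x)\}$. There $|Ric-\frac s4g|\lesssim\tau^5\rho^{-\gamma}$ by (C2). A minimizing geodesic spends length $O(\ell)$ in $\{\rho\le\ell\}$, so the integral of $\rho^{-\gamma}$ along it is $O(\rho(x)^{1-\gamma})$. The first variation of length now gives the bound on $\partial_t\rho$.

(b) This holds at time $t_0$. At points where $\rho\asymp\rho_1$, part (a) gives
$$\partial_t\log(\rho/\rho_1)\le-\tfrac s4+C\tau^2+201/\tau<0 .$$

(c) On $\{\rho\ge\rho_2\}$ the map $\varphi$ is a local diffeomorphism that changes lengths by a factor $1+O(\delta)$. Following a shortest path from $x$ towards the cores until $\rho=\rho_2$ gives $\sigma(\varphi(x))\le2\rho_2+2\rho(x)$. Conversely, lift the radial geodesic from $\varphi(x)$ to the nearest pole. The lift must reach $\{\rho=\rho_2\}$, so $\rho(x)\le\rho_2+2\sigma(\varphi(x))$.

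Over $\{\sigma>2\rho_2\}$ the map $\varphi$ is a proper local diffeomorphism. Its number of sheets is constant in time and equals one at $t_0$. The metric $\varphi_*g$ solves the Ricci-DeTurck flow with background $\gb$. So $h$ solves \eqref{eq:lich} up to terms
\begin{equation}\label{eq:quad}
h*\nabla^2h+\nabla h*\nabla h+Rm_{\gb}*h*h ,
\end{equation}
whose coefficients are smooth functions of $h$. We have $|h|\lesssim w\lesssim\delta$. By \eqref{eq:distort}, on a backward parabolic ball of radius $c\min(r,\sigma)$ the weight is bounded by a multiple of its value at the center. The local estimates for this equation \cite[Appendix A]{BK} give the claim.

(d) On this set $\sigma\circ\varphi\gtrsim\tau^{11}$ and $w\lesssim\tau^{45}$. So $|Rm_g-\varphi^*Rm_{\gb}|\lesssim\tau^{23}$ by (c). Now use \eqref{eq:bg}.
\end{proof}

\begin{lem}\label{lem:blow}
Consider a sequence of controlled flows, times $t_i\to T$, and scales $\ell_i$. After passing to a subsequence, the metrics $\ell_i^{-2}g_i(t_i)$ near the bubble converge smoothly as follows.
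\begin{enumerate}[label=(\alph*)]
\item If $\ell_i=\eps(t_i)$, the limit is a hyperk\"ahler metric $g_\infty$ on $X$ with $|g_\infty-g_*|\le\delta$.
\item If $\eps(t_i)\ll\ell_i\lesssim\rho_3(t_i)$, the limit is the flat cone $(\R^4\setminus\{0\})/\Gamma$, and $\rho/\ell_i$ converges to the distance from the vertex.
\end{enumerate}
If $\ell_i\ll\rho_3(t_i)$, the flows $\ell_i^{-2}g_i(t_i+\ell_i^2t)$ converge to the corresponding stationary flow on an interval $I$ as in section 3. If $I$ has a left endpoint, it corresponds to the initial time.
\end{lem}
\begin{proof}
Let $\ell_i\ll\rho_3$. We have $\ell_i^2(s+\tau^5\ell_i^{-\gamma})\to0$. So on bounded rescaled time intervals the relative changes of $\tau$, $\eps$ and $\rho$ tend to zero, by Lemma \ref{lem:basic}(a). For the same reason the rescaled tensors $F$ tend to zero. The bound $|Rm|\lesssim\rho^{-2}$, Shi's estimates and (C1) give a smooth stationary limit with $F=0$. It is $\delta$-close to $g_*$ or to the flat cone in the limit of the charts, and in the second case Lemma \ref{lem:recog}(b) applies. If $\ell_i\asymp\rho_3$, use Lemma \ref{lem:basic}(c) instead.
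\end{proof}

\section{The evolution of the bubble}
The goal of this section is Proposition \ref{prop:period}, which says that a controlled bubble keeps its normalized periods up to an error $O(\tau^5)$. We first improve (C2).

\begin{prop}\label{prop:F}
On $\{\rho\le2\rho_3\}$ a controlled flow satisfies $|F'|\le o(1)\,\tau^5\rho^{-\gamma}$.
\end{prop}
\begin{proof}
Otherwise there are controlled flows with $t_0\to T$ and points $(x_i,t_i)$ at which $|F'|\ge c\tau^5\rho^{-\gamma}$. By Lemma \ref{lem:basic}(d) we have $\rho(x_i,t_i)\le\tau_i^{11}$. After passing to a subsequence, put $\ell_i=\eps(t_i)$ if $\rho(x_i,t_i)/\eps(t_i)$ is bounded, and $\ell_i=\rho(x_i,t_i)$ if this ratio tends to infinity. By \eqref{eq:blocks} and \eqref{eq:bg},
\begin{equation}\label{eq:Aprime}
|(D_t-\Delta)A'|\lesssim|F'|^2+\tau^{-3},\qquad|(D_t-\Delta)B|\lesssim|Rm|\,|B| .
\end{equation}
Rescale space and time by $\ell_i$, and divide $F'$ by $\tau_i^5\ell_i^{-\gamma}$. The right side of the first inequality then tends to zero. By Lemma \ref{lem:blow} and parabolic estimates, a subsequence converges in $C^1_{loc}$ to a non-zero limit $A_\infty+B_\infty$, which is bounded by $C|x|^{-\gamma}$. By \eqref{eq:init} the limit vanishes at the left endpoint of $I$, if there is one.

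The tensor $A_\infty$ solves the heat equation, so $A_\infty=0$ by Lemma \ref{lem:heat}. If the limit space is the flat cone, the same argument applies to $B_\infty$, and we have a contradiction.

So the limit space is $(X,g_\infty)$, which is ALE. The identity of $\Lambda^+$ is parallel, so \eqref{eq:bianchi} also holds for $F'$. Hence at each time $B_\infty$ is a triple of closed anti-self-dual forms.

\smallskip\noindent\textit{Claim: These forms are exact.}

\smallskip\noindent\textit{Proof of Claim:} Put $\vartheta_i=\tau_i^5\eps(t_i)^{2-\gamma}$. In the rescaled metric $|F|\lesssim\vartheta_i$ on $X_{2L_0}$. Lemma \ref{lem:frames} gives frames with $|\nabla\omega|\lesssim\vartheta_i$, and they subconverge to a parallel frame. By \eqref{eq:exact}, the integrals of $F\omega_j$ over the spheres $S_a$ are $O(\vartheta_i^2)$. In the rescaled metric $F-F'$ has size $O(s\eps^2)$, which is negligible compared with $\vartheta_i$. Dividing by $\vartheta_i$, we find that the periods of $A_\infty+B_\infty=B_\infty$ vanish. \hfill$\blacksquare$

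\smallskip
Let $\alpha$ be one of the three forms. The Weitzenb\"ock formula and the refined Kato inequality $|\nabla\alpha|^2\ge\frac32|\nabla|\alpha||^2$ of \cite{CGH} give $\Delta|\alpha|^{1/2}\ge-C|Rm|\,|\alpha|^{1/2}$. On the end of $X$ we have $|Rm|=O(|x|^{-6})$. Comparison with $C|x|^{-3/2}+\eta|x|^{-\gamma/4}$, for $\eta\to0$, shows that $\alpha=O(|x|^{-3})$.

Radial integration from infinity gives a primitive of size $O(|x|^{-2})$ on the end. It extends over $X$, because $\alpha$ is exact and $H^1(S^3/\Gamma;\R)=0$. By Stokes' theorem $\int|\alpha|^2=-\int\alpha\wedge\alpha=0$. Thus $B_\infty=0$, which is a contradiction.
\end{proof}

The bound in (C2) is very large on the core. For the block $A$ we can do much better. Put
$$e(t)=\tau_0^{-3/2}\ \text{ for }t<t_0+\tau_0^{20},\qquad e(t)=\tau^4\ \text{ otherwise}.$$
Then $\int_t^Te\lesssim\tau^5$ for all $t\ge t_0$.

\begin{lem}\label{lem:A}
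A controlled flow satisfies $|A'|\lesssim e$ on $\{\rho\le\rho_3/8\}$, and $\eps|\nabla A|\lesssim e$ on $\{\rho\le L\eps\}$ for each fixed $L$.
\end{lem}
\begin{proof}
By \eqref{eq:Aprime} and (C2), the function $u=|A'|$ satisfies $(\partial_t-\Delta)u\le f$ with $f=C(\tau^{-3}+\tau^{10}\rho^{-2\gamma})$. Let $\ell=\rho_3(t)/8$, and let $Q$ be the part of $\{\rho\le2\ell\}$ with times in $[t-4\ell^2,t]$. By (C1), the time slices of $Q$ have volume $\asymp\ell^4$ and satisfy a uniform Euclidean Sobolev inequality. By Lemma \ref{lem:basic}(a), functions of $\rho/\ell$ serve as cutoffs. By (C2), the average of $(\ell^2R)^4$ over $Q$ is small, which controls the change of the volume form.

Moser's local maximum principle therefore applies with uniform constants. For $t\ge t_0+\frac12\tau_0^{20}$ it gives
$$\sup_{\{\rho\le\ell\}}u(\cdot,t)\lesssim\Big(\frac1{|Q|}\int_Qu^2\Big)^{1/2}+\ell^2\Big(\frac1{|Q|}\int_Qf^4\Big)^{1/4}\lesssim\tau^5\ell^{-\gamma}+\tau^{17}\lesssim\tau^4 .$$
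At earlier times we apply it up to $t_0$ to $(u-C\tau_0^{-3/2})_+$, which vanishes initially by \eqref{eq:init}. The gradient bound is the local estimate at scale $\eps$ for the first inequality in \eqref{eq:Aprime}, since $\eps^2f\ll\tau^4$.
\end{proof}

We now define the periods of a controlled flow. On $\{\rho\lesssim\rho_2\}$ we have $|F|\lesssim\rho^{-2\gamma}$. Apply Lemma \ref{lem:frames} on the core of a chart, and extend the frame by parallel transport along the radial rays of the chart. Integrating the curvature along the rays gives
\begin{equation}\label{eq:good}
|\nabla\omega|\le C_0\rho^{1-2\gamma}\quad\text{on }\{\rho\le\rho_2\}.
\end{equation}
Take $C_0$ to be twice the constant that this construction gives, and call a frame satisfying \eqref{eq:good} \emph{good}. A good frame and a chart define a \emph{normalized period} $Z\in V$ by
$$Z(S_a)=\eps^{-2}\int_{\Psi(S_a)}\omega .$$

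This depends very little on the choices. For two charts, the cycles $\Psi(S_a)$ and $\Psi'(S_a)$ lie in $\Psi(X_L)$ for a fixed $L$. They are homologous there and have area $O(\eps^2)$, so they bound a chain of volume $O(\eps^3)$. By Stokes' theorem, a change of chart changes $Z$ by $O(\eps^{2-2\gamma})$. Two good frames differ by a map to $SO(3)$, and
\begin{equation}\label{eq:osc}
\text{its oscillation on }\{\rho\le\ell\}\text{ is }O(\ell^{2-2\gamma})\quad\text{for }\eps\le\ell\le\rho_1 .
\end{equation}
So $Z$ is well defined up to a rotation and an error $O(\eps^{2-2\gamma})$.

\begin{prop}\label{prop:period}
Let $(q,t_1)$ be controlled, and let $Z,Z'$ be normalized periods at times $t\le t'$ in $[t_0,t_1]$. Then
$$\dist\big(Z',SO(3)Z\big)\lesssim(T-t)^5 .$$
\end{prop}
\begin{proof}
Divide $[t,t']$ into steps of length $\eps^{3/2}$, where $\eps$ is evaluated at the start of the step. The last step may be shorter. At the start of a step $J$ choose a chart $\Psi$ and a good frame $\omega$. During the step keep $\Psi$ fixed and evolve the frame by $D_t\omega=0$.

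By (C2), the metric on $\Psi(X_L)$ changes by a factor $1+o(1)$ during the step, and this set stays in $\{\rho\lesssim\eps\}$. On it, \eqref{eq:frame} and Lemma \ref{lem:A} give
\begin{equation}\label{eq:step}
\eps|\nabla\omega|\lesssim\eps^{2-2\gamma}+\int_Je .
\end{equation}
In particular $|\nabla\omega|\lesssim\eps^{1/3}$. Lemma \ref{lem:A} also gives $A=\frac s{12}+O(e)$ and hence $R=s+O(e)$. So \eqref{eq:frame} becomes
$$\partial_t\omega_j=-\tfrac s3\omega_j-2F\omega_j+O(e).$$
By \eqref{eq:eps} we have $(\eps^2)'=-\frac s3\eps^2$. Together with \eqref{eq:exact} this yields
$$\Big|\frac d{dt}\,\eps^{-2}\int_{\Psi(S_a)}\omega\Big|\lesssim e+\eps^{2/3}.$$

At the end of the step we pass to a new chart and a new good frame. As in the discussion before the proposition, this changes the period by a rotation and by an error bounded by the right side of \eqref{eq:step}. For a full step, $\eps^{2-2\gamma}\lesssim\int_J\eps^{1/3}$. Summing over all steps gives
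$$\dist\big(Z',SO(3)Z\big)\lesssim\int_t^T(e+\eps^{1/3})+\eps(t)^{2-2\gamma}\lesssim(T-t)^5 .\qedhere$$
\end{proof}

Control of the periods gives control of the metric.

\begin{prop}\label{prop:chart}
Consider a sequence of controlled flows and times $t_i\to T$ at which normalized periods $Z_i$ satisfy $\dist(Z_i,\cO)\to0$. Then there are charts $\Psi_i$ at time $t_i$, defined on $\{\eps|x|\le3\rho_3\}$, for which the left side of the inequality in (C1) tends to zero uniformly.
\end{prop}
\begin{proof}
Every limit $g_\infty$ in Lemma \ref{lem:blow}(a) has a period in $\cO$, because good frames subconverge to parallel frames. By Lemma \ref{lem:recog}(a) we obtain charts on $X_{L_i}$ with error tending to zero, for some $L_i\to\infty$.

Let $\ell$ be a dyadic scale between $L_i\eps/8$ and $4\rho_3$. Lemma \ref{lem:blow}(b) gives an embedding of the annulus $\{\ell/4\le|x|\le4\ell\}$ of the cone, under which the metric is nearly flat and $\rho/|x|$ is nearly $1$. The errors tend to zero uniformly in $\ell$, as the lemma applies to every sequence of scales.

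On their overlap, two consecutive embeddings differ by a map that is close to an isometry of the cone. Working outwards from $X_{L_i}$, compose each new embedding with this isometry and interpolate on the overlap. Isometries of the cone preserve both $g_{eucl}$ and $|x|$, so the errors do not accumulate. Since $g_*-g_{eucl}=O(|x|^{-4})$, the result is the required chart. It lies in $M^+$, because $\varphi$ maps the boundary of $M^+$ to $\Sigma$, where $\sigma\gg\rho_3$.
\end{proof}

\section{Comparison with the degenerate neckpinch}
In this section we improve (C3). For a controlled pair define
$$P(q,t)=\tau^{-\mu}\,\Pi\big(\chi_th(t)\big)\in\cU .$$
This is a continuous function on $\Omega$. The main result of the section is the following.

\begin{prop}\label{prop:h}
Let $(q,t_1)$ be controlled, with $P(q,t_1)=0$. Then $|h|\le o(1)\,w$ on $\{\sigma\ge10\rho_2\}$ for all $t\in[t_0,t_1]$, and $|p|=o(1)$.
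\end{prop}

We begin at the scale $\rho_2$, where the weight is not small.

\begin{lem}\label{lem:inner}
Fix $L$. On $\{\rho_2/2\le\rho\le L\rho_2\}$ a controlled flow satisfies $|\varphi^*\gb-g|=o(1)$ and $\sigma\circ\varphi=(1+o(1))\rho$. On $\{\rho\le\rho_2\}$ it satisfies $\dist(\varphi,o_+)\le(1+o(1))\rho_2$.
\end{lem}
\begin{proof}
Take any sequence of controlled flows with $t_0\to T$, and any times $t_i$. Rescale domain and target by $\rho_2(t_i)$. By Lemma \ref{lem:blow} the domains converge to the flat cone, and by Lemma \ref{lem:basic}(b) the set $\cK$ disappears into the vertex. The targets converge to $\R^4$.

By (C3) and Lemma \ref{lem:basic}(c), the rescaled maps are bounded by $C(1+|x|)$. On compact sets they take values in balls that are small compared with the curvature scale of the target, so they satisfy local gradient estimates. A subsequence converges to an equivariant solution $\varphi_\infty:(\R^4\setminus\{0\})\times I\to\R^4$ of the heat equation. It extends across the origin and has linear growth.

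If $I$ has a left endpoint, then $\varphi_\infty$ is a linear isometry at that time, and hence at all times. If not, then $\varphi_\infty$ is affine and independent of time. In this case (C3) gives
$$|\varphi_\infty^*g_{eucl}-g_{eucl}|\le\delta/|\varphi_\infty|\lesssim|x|^{-1}\quad\text{for }|x|>1 .$$
So the linear part is orthogonal. By equivariance $\varphi_\infty(0)$ is fixed by $\Gamma$, so it is zero. This proves the first statement.

For the second, put $v=\dist(\varphi,o_+)^2/\rho_2^2$ on $\{\rho\le\rho_2\}$. Near $o_+$ the squared distance is convex and $Ric_{\gb}\ge\frac s8\gb$. Hence
$$(\partial_t-\Delta)v\le\big(-\tfrac s4+400/\tau\big)v\le0 .$$
We have $v=0$ on $\partial\cK$, and $v\le1+o(1)$ at time $t_0$ and on $\{\rho=\rho_2\}$. The maximum principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:h}]
Suppose there are controlled pairs with $P=0$ and $t_0\to T$, and points $(y_i,t_i)$ at which $|h|\ge cw$. We use the subscript $i$ for values at these points. By Lemma \ref{lem:inner} we have $\sigma_i/\rho_2(t_i)\to\infty$, so $w_i\to0$.

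We will rescale the background around $(y_i,t_i)$ and divide $h$ by $w_i$. The terms \eqref{eq:quad} disappear in the limit. By Lemma \ref{lem:basic}(c), a subsequence converges smoothly to a non-zero solution $h_\infty$ of \eqref{eq:lich}, provided $w/w_i$ is locally bounded.

Suppose first that $d_i/\sqrt{\tau_i}\to\infty$. Consider points $(y',t')$ with $t'\le t_i$ at bounded parabolic distance from $(y_i,t_i)$ at the scale $r_i$. Since $r_i\lesssim\sqrt{\tau_i}$, the distortion estimate \eqref{eq:distort} gives
\begin{equation}\label{eq:slow}
d(y',t')\le(1+o(1))\,d_i .
\end{equation}
If $t'=t_0$, then \eqref{eq:inith}, \eqref{eq:slow} and \eqref{eq:w} show that $|h(y',t_0)|/w_i\to0$. So in the first two cases below, $h_\infty$ vanishes at the left endpoint of $I$, if there is one.

\smallskip\noindent\textit{Case 1: $\sigma_i/\lambda_i\to0$.} Here $r_i\asymp\lambda_i$, which forces $d_i/\sqrt{\tau_i}\to\infty$. Rescale by $\sigma_i$. The limit space is $\R^4\setminus\{0\}$. Comparing $w_1$ and $w_2$ separately with their values at $(y_i,t_i)$ gives $|h_\infty|\lesssim|x|^{-\gamma}+|x|^{-1}$. This contradicts Lemma \ref{lem:heat}.

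\smallskip\noindent\textit{Case 2: $\sigma_i\gtrsim\lambda_i$ and $d_i/\sqrt{\tau_i}\to\infty$.} Rescale by $r_i$. The limit is a rotationally symmetric $\kappa$-solution, and $w_2$ is negligible by \eqref{eq:w}. If the rescaled distance to the poles tends to infinity, then $\lambda/\sigma\lesssim r/\sigma\to0$ locally. So $|h_\infty|\lesssim R^{3/2}$ by \eqref{eq:slow}.

Otherwise a pole stays at bounded distance, and $r_i\asymp\lambda_i$. Then $|h_\infty|\lesssim R^{3/2}(1+1/\sigma)^\gamma$ away from the pole, and $R\asymp1$ near the pole at all times. The singularity is removable, and local estimates give $|h_\infty|\lesssim R^{3/2}$ again. In both situations Lemma \ref{lem:kappa} gives a contradiction.

\smallskip\noindent\textit{Case 3: $d_i\lesssim\sqrt{\tau_i}$.} Rescale by $\sqrt{\tau_i}$, and keep the whole interval $[t_0,t_1]$. The limit is the shrinking cylinder, and $w_i\asymp\tau_i^\mu$. On $\{|y|\le2Y\}$ we have
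\begin{equation}\label{eq:dom}
|h|\lesssim\tau^\mu(1+|y|)^m .
\end{equation}
If $\tau_0/\tau_i$ stays bounded, then $h_\infty$ lies in $\cU$ at the initial time, by the choice of initial data. If $\tau_1/\tau_i$ stays away from zero, then $\Pi h_\infty=0$ at the final time. This follows from $P(q,t_1)=0$ by dominated convergence and \eqref{eq:dom}. So Lemma \ref{lem:cyl} gives a contradiction.

\smallskip
After passing to a subsequence one of the three cases occurs, so $|h|\le o(1)w$. At time $t_0$ this says that $p$ is $o(1)$ on $\{|y|\le1\}$. As $\cU$ is a finite dimensional space of polynomials in $y$, we get $|p|=o(1)$.
\end{proof}

\section{Proof of the main theorem}
It remains to choose $q$. We define a continuous map on $\Omega$ whose zeros satisfy all the improved estimates, and we show that it has zeros at times arbitrarily close to $T$.

\subsection{A continuous period map}
Fix a point $x_0\in\cK$. Let $\omega^0(q,t)$ be the frame at $x_0$ that equals $\eps_0^2\omega_\zeta$ at time $t_0$ and evolves by $D_t\omega^0=0$. Consider the normalized periods of good frames with $\omega(x_0)=\omega^0(q,t)$. By Lemma \ref{lem:basic}(b) and \eqref{eq:osc}, they form a set of diameter $O(\rho_1)$.

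Near any point of $\Omega$ one can use a single chart and a good frame that depends continuously on $(q,t)$. A partition of unity therefore gives a continuous map $Z:\Omega\to V$ that is within $C\tau^5$ of these periods. At time $t_0$ the frame $\eps_0^2\omega_\zeta$ on the core extends to a good frame, so $Z(q,t_0)=\zeta+o(1)$. By Proposition \ref{prop:period},
\begin{equation}\label{eq:drift}
\dist\big(Z(q,t'),SO(3)Z(q,t)\big)\lesssim(T-t)^5\quad\text{for }t\le t',\ (q,t')\in\Omega .
\end{equation}
For $\beta$ small, $Z$ thus takes values in a tubular neighborhood of $\cO$. Let $\pi$ be the nearest point projection onto $\cO$.

The set $\Omega$ deformation retracts onto $\cB\times\{t_0\}$ by decreasing $t$, and $SO(3)\to\cO$ is a fibre bundle. By homotopy lifting there is a continuous map $\Theta:\Omega\to SO(3)$ with $\Theta\zeta_*=\pi(Z)$ and $\Theta(q,t_0)=\mathrm{id}+o(1)$. Define
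$$\Phi=\big(P,\ \Theta^{-1}Z-\zeta_*\big):\Omega\to\cU\times\mathcal N .$$
Then $\Phi(q,t)=0$ exactly when $P(q,t)=0$ and $Z(q,t)\in\cO$.

\subsection{The degree argument}
\begin{lem}\label{lem:compact}
If $t_0$ is close enough to $T$, then for every $t_*<T$ the set $\Phi^{-1}(0)\cap\{t\le t_*\}$ is a compact subset of $\Omega$.
\end{lem}
\begin{proof}
Let $\Phi(q,t_1)=0$. By \eqref{eq:drift},
\begin{equation}\label{eq:near}
\dist(Z(q,t),\cO)\lesssim\tau^5\quad\text{for }t\in[t_0,t_1].
\end{equation}
Taking $t=t_0$ gives $|\zeta-\zeta_*|=o(1)$, and Proposition \ref{prop:h} gives $|p|=o(1)$. So $q$ stays away from $\partial\cB$. For $t_0$ close to $T$, the conditions of Definition \ref{def:control} also hold with room to spare:
\begin{itemize}
\item (C1) holds on $\{\eps|x|\le3\rho_3\}$ with $\delta/2$, by \eqref{eq:near} and Proposition \ref{prop:chart}.
\item (C2) holds on $\{\rho\le2\rho_3\}$ with half the bound, by Proposition \ref{prop:F}.
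\item On $\{\rho\ge\frac34\rho_2\}$ we have $\sigma\circ\varphi\ge\frac23\rho_2$ and $|\varphi^*\gb-g|\le\frac12w\circ\varphi$. On $\{\rho\le\frac54\rho_2\}$ we have $\dist(\varphi,o_+)\le\frac32\rho_2$. This follows from Lemma \ref{lem:basic}(c), Lemma \ref{lem:inner} and Proposition \ref{prop:h}.
\end{itemize}

Now fix such a $t_0$, and let $(q_j,t_j)\to(q,t)$ be a sequence of zeros with $t_j\le t_*$. By Lemma \ref{lem:basic}, the flows $g_{q_j}$ have uniformly bounded curvature on $[t_0,t_j]$. So they are uniformly smooth.

The maps $\varphi_{q_j}$ have bounded gradient on $\{\rho\ge\rho_2\}$. On the remaining set they take values in a ball of radius $2\rho_2\ll\lambda$, and they are constant on the boundary. The interior and boundary estimates for harmonic map heat flow into a small convex ball \cite{Jost} bound their derivatives there as well.

Hence the solutions with parameter $q$ exist on $[t_0,t]$ and are the smooth limits of those with parameters $q_j$. The inequalities listed above imply that $(q,t)$ is controlled. It is a zero of $\Phi$ by continuity.
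\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega_t=\{q:(q,t)\in\Omega\}$. By Lemma \ref{lem:compact} and homotopy invariance, the Brouwer degree of $\Phi(\cdot,t)$ on $\Omega_t$ with respect to $0$ is defined and does not depend on $t$. We have $\Omega_{t_0}=\cB$ and
$$\Phi(q,t_0)=\big(\Pi(\chi_{t_0}^2p),\ \zeta-\zeta_*+o(1)\big)=(p,\ \zeta-\zeta_*)+o(1).$$
So for $t_0$ close to $T$ the degree is one. Fix such a $t_0$.

There are then zeros $(q_j,t_j)$ with $t_j\to T$, and we may assume that $q_j\to q$. The limiting argument in the proof of Lemma \ref{lem:compact} shows that $(q,t)$ is controlled for every $t<T$. The estimate \eqref{eq:near} passes to the limit and holds for all $t<T$. We claim that $g=g_q$ is the required flow.

By Proposition \ref{prop:chart}, $\eps(t)^{-2}g(t)$ converges to $g_*$ near each bubble as $t\to T$. In particular $\max|Rm|\gtrsim\eps^{-2}$. By Lemma \ref{lem:basic}, we have $|Rm|\lesssim\rho^{-2}$ on $\{\rho\le\rho_3\}$ and $|Rm|\lesssim\tau^{-3/2}$ elsewhere. Hence $\max|Rm|\asymp\eps^{-2}$, and the maximum is attained where $\rho\lesssim\eps$. Lemma \ref{lem:blow} now gives (i).

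For $t$ near $T$, Lemma \ref{lem:A} gives $R=s+O(\tau^4)$ on $\{\rho\le\rho_3/8\}$. On the complement, Lemma \ref{lem:basic}(c) and \eqref{eq:w} show that $\varphi_*g$ differs from $\gb$ by $O(\tau^{45})$, with corresponding bounds on derivatives. Together with \eqref{eq:bg} this proves (ii). Finally, (iii) follows from Lemma \ref{lem:blow}(b) at scales $\ell_i\lesssim\rho_3$, and from the same comparison and Theorem \ref{thm:AIK} at larger scales.
\end{proof}

\section*{Appendix A}
\subsection*{Evolution of frames}
In Uhlenbeck's frame a coframe evolves by $\partial_t\theta=-Ric(\theta)$. So a two-form with $D_t\omega=0$ evolves by minus the derivation induced by $Ric$. On a self-dual form, the trace part of $Ric$ induces multiplication by $R/2$ and the traceless part induces $2B$. Hence
$$\partial_t\omega_j=-\tfrac R2\omega_j-2B\omega_j=-\tfrac R2\omega_j+2A\omega_j-2F\omega_j .$$
In the same frame the Levi-Civita connection evolves by the divergence of its curvature. On $\Lambda^+$ this divergence is a constant multiple of $*d_\nabla{*F}=*d_\nabla(A-B)$. By \eqref{eq:bianchi} the latter equals $2*d_\nabla A$. This proves \eqref{eq:frame}.

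\subsection*{The Anderson-Chow inequality}
Let $K_0,K_1\ge0$ be the radial and tangential sectional curvatures of a rotationally symmetric four-manifold. In an adapted orthonormal basis with sectional curvatures $K_{ik}$,
$$R_{ikjl}h_{ij}h_{kl}=\sum_{i\ne k}K_{ik}\big(h_{ii}h_{kk}-h_{ik}^2\big)\le\Big(K_1+\sqrt{K_1^2+3K_0^2}\Big)|h|^2 .$$
The factor on the right is the largest eigenvalue of the matrix $(K_{ik})$. On the other hand,
$$\frac{|Ric|^2}R=\frac{2(K_0^2+K_0K_1+K_1^2)}{K_0+K_1}=K_1+\frac{2K_0^2+K_0K_1+K_1^2}{K_0+K_1}.$$
The inequality used in Lemma \ref{lem:kappa} thus follows from the identity
$$(2K_0^2+K_0K_1+K_1^2)^2-(K_0+K_1)^2(K_1^2+3K_0^2)=K_0^2(K_0-K_1)^2 .$$

\end{document}
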